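# The smallest eigenvalue gaps of Wigner matrices are universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the smallest eigenvalue gaps of a real symmetric or complex Hermitian generalized Wigner matrix have the same Poisson limit as in the Gaussian case. We assume nothing about the smoothness or support of the entries, and we treat the whole spectrum. In particular, the minimal gap $\delta_{\min}$ of a random symmetric $N\times N$ sign matrix satisfies $\mathbb P(N\delta_{\min}>x)\to e^{-x^2/16}$. The proof resamples a few entries, which makes each small gap perform a random walk. The steps may be discrete, but they satisfy a weak Cramér condition of the kind introduced by Angst and Poly.

## 1. Introduction

### The model

Let $\beta=1$ (real symmetric) or $\beta=2$ (complex Hermitian), and put $d=\beta+1$. Write a self-adjoint $N\times N$ matrix as
$$X=\sum_\alpha x_\alpha E_\alpha+\operatorname{diag}(X_{aa}).$$
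Here $E_\alpha$ runs over the matrices $e_ae_b^*+e_be_a^*$ with $a<b$ and, if $\beta=2$, also over $i(e_ae_b^*-e_be_a^*)$. We call $X$ *admissible* if, uniformly in $N$:

* the real variables $x_\alpha, X_{aa}$ are independent and centred, with bounded moments of every order;
* $s_\alpha:=\mathbb E x_\alpha^2\ge c>0$;
* $\sum_b\mathbb E|X_{ab}|^2$ does not depend on $a$ and equals $N+O(1)$.

Fix $\mu\in\mathbb R$, let $J$ be the all-ones matrix, and let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of
$$H=N^{-1/2}(X+\mu J).$$
This class contains the generalized Wigner matrices of [B, Z]. Up to an affine change, it also contains the adjacency matrices of dense Erdős–Rényi graphs. The process of smallest gaps is
$$\chi_N=\sum_{j<N}\delta_{(N^{1+1/d}(\lambda_{j+1}-\lambda_j),\ \lambda_j)}\qquad\text{on }[0,\infty)\times\mathbb R.$$

### Previous results

The smallest gaps were determined for the GUE by Vinson [V] and Ben Arous–Bourgade [BB], and for the GOE by Feng–Tian–Wei [FTW]. Bourgade [B] proved universality in the bulk for entries with a sufficiently smooth density, and asked whether smoothness is needed.

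Zhang [Z] proved universality of the smallest bulk gap for *complex* matrices whose entries are supported on sufficiently many points. His method reaches the scale $N^{-3/2+\varepsilon}$, which just misses the real case. He conjectured the real case and, more strongly, that two support points suffice in both classes.

For symmetric sign matrices even the order of the minimal gap was unknown. In our normalization, the best lower bounds were $N^{-2-o(1)}$, by Nguyen–Tao–Vu [NTV], and order $N^{-2}$, by Campos–Jenssen–Michelen–Sahasrabudhe [CJMS].

### The result

**Theorem.** For every admissible $X$ and every fixed $\mu$, the process $\chi_N$ converges in law to the Poisson process on $[0,\infty)\times[-2,2]$ with intensity
$$\frac{u\,(4-x^2)^{3/2}}{48\pi}\,du\,dx\quad(\beta=1),\qquad\qquad \frac{u^2(4-x^2)^{2}}{48\pi^2}\,du\,dx\quad(\beta=2).$$

Integrating the intensity gives the law of the minimal gap $\delta_{\min}$ over the whole spectrum.

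**Corollary.** For $x\ge0$,
$$\mathbb P\big(N^{3/2}\delta_{\min}(H)>x\big)\to e^{-x^2/16}\quad(\beta=1),\qquad \mathbb P\big(N^{4/3}\delta_{\min}(H)>x\big)\to e^{-32x^3/(135\pi^2)}\quad(\beta=2).$$
For a uniformly random symmetric $\pm1$ matrix, $\mathbb P(N\delta_{\min}>x)\to e^{-x^2/16}$. For the adjacency matrix of $G(N,p)$ with $p\in(0,1)$ fixed, the limit is $e^{-x^2/(16p(1-p))}$.

The theorem answers Bourgade's question and proves the strong form of Zhang's smallest-gap conjecture in both symmetry classes. It also removes the restriction to the bulk and allows a nonzero mean. We do not obtain a rate of convergence.

### The method

Angst and Poly [AP] observed that small-ball estimates and Edgeworth expansions do not need the classical Cramér condition. It is enough that the *average* modulus of the characteristic functions stays *polynomially* far from 1, and generic discrete laws have this property.

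We apply their idea as follows. A small isolated gap is the length of a vector in $\mathbb R^d$, namely the traceless part of a $2\times2$ block. Resampling entries preserves the law of $H$ and makes this vector perform a random walk. When $\beta=1$, one step has size $N^{-3/2}$, exactly the size of the smallest gap, so lattice effects could destroy universality. Section 3 excludes them by proving a mean weak Cramér condition.

Section 4 derives a local limit theorem for the walks. It expresses gap statistics at scale $\delta/N$ through those at scale $\delta^{0.95}/N$. Finitely many iterations lead to an almost microscopic scale, which is treated in Section 5.

Yakir and Zeitouni [YZ], following Liggett and Biskup–Louidor, used a law-preserving perturbation to obtain a Poisson limit for minima of Gaussian polynomials. Cook and Nguyen [CN] used local limit theorems to prove universality of those minima. Other borrowed ideas are credited where they appear.

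## 2. Preliminaries

"W.h.p." means with probability $1-o(1)$. We write $Y\prec y$ if $\mathbb P(|Y|>N^\varepsilon y)\le N^{-C}$ for all fixed $\varepsilon,C>0$ and large $N$, uniformly in all indices.

Replacing $H$ by $-H$, we assume $\mu\ge0$. Write
$$H=W+Mee^*,\qquad W=N^{-1/2}X,\quad M=\mu\sqrt N,\quad e=N^{-1/2}(1,\dots,1)^T.$$
Let $K=NH$, with eigenvalues $\Lambda_j=N\lambda_j$ and orthonormal eigenvectors $u_j$, real if $\beta=1$. Put $g_j=\Lambda_{j+1}-\Lambda_j$ and $g_0=g_N=\infty$. Let $\gamma_j$ be the $j/N$-quantile of the semicircle law, and $m_{sc}$ its Stieltjes transform.

Let $p_\sigma(y)=(2\pi\sigma^2)^{-d/2}e^{-|y|^2/(2\sigma^2)}$, for $y$ in $\mathbb R^d$ or $\mathbb R$. For a fixed $0\le w\in C_c^\infty(\mathbb R)$, our main statistic is
$$\Theta_w(H;\sigma)=\frac1N\sum_{j<N}w(\gamma_j)\,p_\sigma(g_j).$$

### Quoted results

**Rigidity and the isotropic local law.** For admissible $X$,
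$$|\lambda_k(W)-\gamma_k|\prec N^{-2/3}\min(k,N+1-k)^{-1/3}.\tag{1}$$
For fixed $\tau\in(0,1)$ and deterministic unit vectors $v,v'$,
$$\sup_{|\Re z|\le3,\ \Im z=N^{-1+\tau}}\big|\langle v,(W-z)^{-1}v'\rangle-m_{sc}(z)\langle v,v'\rangle\big|\prec N^{-\tau/2}.\tag{2}$$
See [EYY], [EKYY] and [BEKYY, Theorems 2.12–2.14]. The results of [EKYY] and [BEKYY, Theorem 2.14] allow a vanishing diagonal; see also [HKR].

In particular, $\|W\|\le3$ outside an event of superpolynomially small probability. We also use the Füredi–Komlós bound $\|T\|\prec\sqrt N$ for self-adjoint $T$ with independent centred entries and bounded moments.

**The Gaussian case.** For the GOE and GUE, the convergence in the Theorem holds on $[0,\infty)\times(-2+\varepsilon,2-\varepsilon)$ for every $\varepsilon>0$; see [BB] and [B, Theorem 1.2]. For the GOE, the first marginal of $\chi_N$, over the whole spectrum, converges to a Poisson process of intensity $u\,du/8$ [FTW, Theorem 1].

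**Lemma 1.** The Theorem holds for the GOE and GUE with $\mu=0$.

*Proof.* We must show that the regions within $\varepsilon$ of $\pm2$ are negligible as $\varepsilon\to0$.

For $\beta=1$, the total number of points with $u\le x$ dominates the number in the bulk. Both have Poisson limits, with means $x^2/16$ and $x^2/16-o_\varepsilon(1)$. So they differ with limiting probability $o_\varepsilon(1)$.

For $\beta=2$, the two-point function is $|\Phi(y)\wedge\Phi(y')|^2$, where $\Phi$ is the vector of the first $N$ rescaled Hermite functions. The classical bound $|\Phi|^2\le CN$ and the ladder relations give $|\Phi'|^2\le CN^3$. The two-point function is therefore at most $CN^4|y-y'|^2$. So the expected number of points with $u\le x$ in these regions is $O(x^3\varepsilon)$. ∎

### Consequences of the local law

By interlacing, (1) also holds for $\lambda_k(H)$, $k<N$.

Suppose $\mu>0$ and $\|W\|\le3$. Let $\nu_1\le\dots\le\nu_{N-1}$ be the eigenvalues of the compression of $W$ to $e^\perp$. Interlacing, comparison of traces and the Schur complement formula give
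$$\sum_{k<N}|\nu_k-\lambda_k|=\lambda_N-\langle e,He\rangle\le\frac9{M-6}.\tag{3}$$
Since $\langle e,We\rangle\prec N^{-1/2}$, it follows that $|\lambda_N-M|\prec N^{-1/2}$.

**Lemma 2.** All unit eigenvectors $u$ of $H$, and of its principal minors of sizes $N-1$ and $N-2$, satisfy $\|u\|_\infty\prec N^{-1/2}$. Moreover,
$$\sup_{E\in\mathbb R}\sum_k(1+|\Lambda_k-E|)^{-1}\prec1.$$

*Proof.* Let $R=(W-z)^{-1}$ with $z$ as in (2). There $|m_{sc}|\asymp1$. If $\mu>0$, then
$$(H-z)^{-1}=R-\frac{Ree^*R}{M^{-1}+\langle e,Re\rangle}.$$
So in all cases the diagonal entries of $(H-z)^{-1}$ are bounded. Take imaginary parts. For eigenvalues in $[-3,3]$ we get $\|u\|_\infty^2\le CN^{-1+\tau}$, and at most $CN^\tau$ of them lie in any interval of length $N^{-1+\tau}$.

The only other eigenvalue is $\lambda_N\ge M-3$, when $\mu>0$. Its eigenvector satisfies $\lambda_Nu^\perp=(Wu)^\perp$, where $\perp$ denotes projection on $e^\perp$. Hence $\|u^\perp\|=O(N^{-1/2})$.

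This proves both claims for $H$. The identity $R^{(a)}=R-Re_ae_a^*R/R_{aa}$ transfers (2) to minors, and the same argument applies to them. ∎

### Three close eigenvalues

By admissibility, the characteristic functions $\phi_\alpha$ of the $x_\alpha$ satisfy
$$|\phi_\alpha(t)|^2\le1-ct^2\qquad(|t|\le c_0).\tag{4}$$
Let $y$ be a vector of distinct variables $x_\alpha$. Let $v_1,\dots,v_k$ be real orthonormal vectors with $\|v_i\|_\infty\le\rho$. Esseen's concentration inequality and (4) give
$$\sup_{z\in\mathbb R^k}\mathbb P\big(\max_i|\langle v_i,y\rangle-z_i|\le\rho\big)\le C_k\rho^k\int_{|\theta|\le c_k/\rho}e^{-c|\theta|^2}d\theta\le C_k'\rho^k.\tag{5}$$

The next argument follows [NTV].

**Lemma 3.** For $\rho\ge N^{-1/2}$, we have $\mathbb P(g_j+g_{j+1}\le\rho)\prec\rho^{3\beta}$.

*Proof.* Delete row and column $a$ of $K$. Let $(\Lambda^{(a)}_k,v_k)$ be the eigenpairs of the minor, and let $\sqrt N y$ be the deleted column without its diagonal entry. The eigenvector equation gives
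$$\sqrt N\,|u_j(a)|\,|\langle v_k,y\rangle|\le|\Lambda^{(a)}_k-\Lambda_j|.$$
By Lemma 2, outside a negligible event at least $N^{1-\varepsilon}$ indices $a$ have $N|u_j(a)|^2\ge\frac12$. By interlacing, for $i=1,2$,
$$\mathbb P(\Lambda_{j+i}-\Lambda_j\le\rho)\le N^{\varepsilon-1}\sum_a\mathbb P\Big(\Lambda^{(a)}_{j+i-1}-\Lambda^{(a)}_j\le\rho,\ \max_{j\le k<j+i}|\langle v_k,y\rangle|\le2\rho\Big)+N^{-10}.$$
Condition on the minor and apply (5) with radius $N^\varepsilon\rho$ and $\beta i$ real vectors. The inner-product condition costs a factor $C(N^\varepsilon\rho)^{\beta i}$.

The case $i=1$ gives the bound $\prec\rho^\beta$. The same proof gives this bound for minors of size $N-1$. The case $i=2$ then gives $\prec\rho^{\beta}\rho^{2\beta}$. ∎

### A perturbation lemma

**Lemma 4.** Let $\Lambda=\operatorname{diag}(\Lambda_k)$ satisfy $\sup_E\sum_k(1+|\Lambda_k-E|)^{-1}\le L$. Let $V$ be self-adjoint with $|V_{kl}|\le s$, where $sL<1$. Denote the eigenvalues and gaps of $\Lambda+V$ by $\Lambda_j'$ and $g_j'$.

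(a) For every $j$, $|\Lambda'_j-\Lambda_j|\le sL$.

(b) If $16sL\le\rho\le1$, $g_j\le\rho/8$ and $g_{j\pm1}\ge\rho$, then
$$\Big|g_j'-\sqrt{(g_j+V_{j+1,j+1}-V_{jj})^2+4|V_{j,j+1}|^2}\Big|\le32s^2L/\rho.$$

*Proof.* Shift so that $\Lambda_j=0$. By Cauchy–Schwarz, $\|y\|_1^2\le L\langle y,(1+|\Lambda|)y\rangle$. Hence $\pm V\le sL(1+|\Lambda|)$. The maps $x\mapsto x\pm sL(1+|x|)$ are increasing, so (a) follows from the min–max principle.

For (b), let $P$ project on the coordinates $j,j+1$. Put $Q=1-P$ and $q=\langle Qy,|\Lambda|Qy\rangle$. Then $\|Qy\|_1^2\le2Lq/\rho$. With $h=16s^2L/\rho$ we get
$$|\langle Qy,VQy\rangle|\le \frac q4,\qquad 2|\langle Py,VQy\rangle|\le4s\sqrt{Lq/\rho}\,\|Py\|\le \frac q4+h\|Py\|^2.$$
So $\Lambda+V$ lies between the two matrices
$$\big(P(\Lambda+V)P\pm hP\big)\oplus Q\big(\Lambda\pm\tfrac12|\Lambda|\big)Q.$$
The first block has norm at most $\rho/8+3s<\rho/2$. The second has $j-1$ eigenvalues at most $-\rho/2$, and the rest are at least $\rho/2$. Hence $\Lambda'_j$ and $\Lambda'_{j+1}$ are within $h$ of the eigenvalues of the $2\times2$ block $P(\Lambda+V)P$. ∎

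## 3. A weak Cramér condition

In this section $\beta=1$, and we identify $\alpha$ with the pair $\{a,b\}$. For both values of $\beta$ we set
$$\Omega=\sum_\alpha s_\alpha^{-1}\asymp N^2,\qquad \pi_\alpha=\frac1{\Omega s_\alpha},\qquad B[\alpha]=\operatorname{tr}(BE_\alpha).$$

**Proposition 5.** Fix $r\ge1$ and let $\varepsilon=1/(2000r)$. W.h.p. the following holds simultaneously for all real symmetric $B$. Suppose that

* $\operatorname{rank}B\le r$ and $\max|B_{ab}|\le N^{-1+\varepsilon}$;
* $By=u_j$ for some $j<N$ and some $y$ with $\|y\|_\infty\le N^{-1/2+\varepsilon}$.

Then
$$\sum_\alpha\pi_\alpha\,|\phi_\alpha(NB[\alpha])|\le1-N^{-1/25}.\tag{6}$$

*Proof.* We show that if (6) fails, then $u_j$ lies near a small deterministic set. We then exclude this by a net argument in the style of [RV]. Put $\eta=N^{-1/200}$ and $\tau=N^{-1/400}$.

*Step 1: the resonant frequencies are sparse.* Let $\psi_{ab}=(1-|\phi_{ab}|^2)^{1/2}$. If $x'$ is an independent copy of $x_{ab}$, then
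$$\psi_{ab}(t)=2^{-1/2}\|1-e^{it(x_{ab}-x')}\|_{L^2}.$$
So $\psi_{ab}$ is even and subadditive. By (4), two points of $\{\psi_{ab}\le\eta\}$ are either within $C\eta$ of each other or at least $c_0$ apart.

Hence there is a deterministic set $\Gamma_{ab}\subset[-2N^\varepsilon,2N^\varepsilon]$ of at most $CN^\varepsilon$ points with the following property: every $t$ in this interval with $\psi_{ab}(t)\le\eta$ is within $C\eta$ of $\Gamma_{ab}$. Put $\Gamma_{aa}=\{0\}$.

*Step 2: the structure of $u_j$.* Suppose (6) fails. Then
$$\sum_{a\ne b}\psi_{ab}(2NB_{ab})^2\le CN^2\eta^8.$$
Call $(a,b)$ bad if $a=b$ or $\psi_{ab}(2NB_{ab})>\eta$. There are at most $CN^2\eta^6$ bad pairs. Call a column bad if it contains more than $N\eta^2$ bad pairs. There are at most $N\eta$ bad columns. For each good column $B_b$, the vector $2NB_b$ is within Euclidean distance $C\eta N^{1/2+\varepsilon}$ of a point of $\prod_a\Gamma_{ab}$.

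In the sum $u_j=\sum_by_bB_b$, the bad columns contribute a vector of norm at most $\eta N^{2\varepsilon}$. Among the good columns, choose a basis $B_{b_1},\dots,B_{b_{r'}}$ of their span with maximal volume; here $r'\le r$. By Cramer's rule, every good column is a combination of these with coefficients in $[-1,1]$. So the good columns contribute $\sum_ic_iB_{b_i}$, with $|c_i|\le\|y\|_1\le N^{1/2+\varepsilon}$.

It follows that $u_j$ is within $C_r\eta N^{2\varepsilon}\le\tau/2$ of a subspace spanned by at most $r$ vectors of $\bigcup_b\prod_a\Gamma_{ab}$. There are at most $N^{(r\varepsilon+o(1))N}$ such subspaces.

*Step 3: the union bound.* Take a $\tau/2$-net of the unit ball of each subspace, and truncate all coordinates to $[-\tau,\tau]$. Since $\|u_j\|_\infty\le N^{-1/2+2\varepsilon}\le\tau$, one of the resulting vectors $v$ satisfies $\|v-u_j\|\le\tau$.

When $\|W\|\le3$, we have $Wu_j=\lambda_ju_j+\zeta e$ with $|\lambda_j|\le3$ and $|\zeta|\le6$. Round $\lambda_j$ and $\zeta$ to multiples of $\tau$. We obtain
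$$\|Xv-z\|\le C\tau\sqrt N\tag{7}$$
for some pair $(v,z)$ in a deterministic list of length $N^{(r\varepsilon+o(1))N}$, with $\|v\|\ge\frac12$ and $\|v\|_\infty\le\tau$.

Fix such a pair. Let $I$ index the $\lceil N/2\rceil$ coordinates of $v$ that are largest in modulus, so $\|v_I\|\ge\frac13$. Condition on all variables except those in the block $I^c\times I$. The coordinates $(Xv-z)_a$, $a\notin I$, are then independent. By (7), at least $N/4$ of them are $O(\tau)$. By (5), this has probability at most
$$2^N(C\tau)^{N/4}=N^{-(1/1600-o(1))N}.$$
Since $r\varepsilon=1/2000$, the union bound tends to zero. ∎

## 4. Changing the scale by resampling

Fix $0<\kappa\le1/d$ and put
$$\delta=N^{-\kappa},\qquad\Delta=\delta^{1/20},\qquad\sigma=\Delta^{19},\qquad\rho=\Delta^{14}.$$
Thus $\delta/\sigma=\Delta$ and $\sigma^2/\rho=\delta\Delta^4$. Also $(\sigma\sqrt N)^{-1}\le\Delta$, because $\delta\ge N^{-1/2}$.

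Let $c_N=8N^2/\Omega\asymp1$ and $m=\lceil N\sigma^2/c_N\rceil$. Then $m\ge cN^{1/20}$. Independently of $X$, draw i.i.d. pairs $(\alpha_\ell,x'_\ell)$, $\ell\le m$. The index $\alpha_\ell$ has law $\pi$, and given $\alpha_\ell=\alpha$, the variable $x'_\ell$ has the law of $x_\alpha$. Define
$$K'=NH'=K+\sqrt N\sum_{\ell\le m}(x'_\ell-x_{\alpha_\ell})E_{\alpha_\ell}.$$
The $\alpha_\ell$ are distinct except with probability $O(m^2/N^2)=o(1)$. Therefore **the laws of $H'$ and $H$ differ by $o(1)$ in total variation.** We write $\mathbb E_X$ for expectation given $X$.

### Gaps as random walks

Let $T_0=\sum_\alpha s_\alpha^{-1}x_\alpha E_\alpha$. Let $T_1$ and $T_2$ be the real symmetric matrices with zero diagonal and entries $x_\alpha^2/s_\alpha-1$, formed from the real and the imaginary coordinates respectively. (For $\beta=1$, $T_2=0$.) Then $\|T_i\|\prec\sqrt N$.

Given $X$, the matrix element $V_{kl}=\langle u_k,(K'-K)u_l\rangle$ is a sum of $m$ i.i.d. terms. Each has mean $-\sqrt N\,\Omega^{-1}\langle u_k,T_0u_l\rangle\prec N^{-1}$. By Lemma 2, each has $L^p$ norm $\prec N^{-1/2}$ for every $p$. The Marcinkiewicz–Zygmund inequality gives $V_{kl}\prec\sigma$.

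We can therefore fix a deterministic $L$, with $\log N\le L=N^{o(1)}$, such that w.h.p. $\max|V_{kl}|\le L\sigma$ and
$$\max_\alpha|x_\alpha|,\quad \max_k\sqrt N\|u_k\|_\infty,\quad \max_i\frac{\|T_i\|}{\sqrt N},\quad\sup_E\sum_k\frac1{1+|\Lambda_k-E|}\quad\text{are all at most }L.\tag{8}$$

Split $\{j:g_j\le3L^2\sigma\}$ into the set $\mathcal C$ of indices with $g_{j\pm1}\ge\rho$ and the remaining set $\mathcal B$. No two indices in $\mathcal C$ are adjacent. By Lemma 3,
$$\mathbb E|\mathcal B|\prec N\rho^{3\beta}\le N\delta^d\Delta^2.\tag{9}$$

Define
$$A_j^1=u_{j+1}u_{j+1}^*-u_ju_j^*,\quad A_j^2=u_ju_{j+1}^*+u_{j+1}u_j^*,\quad A_j^3=i(u_ju_{j+1}^*-u_{j+1}u_j^*),$$
where $A_j^3$ is used only if $\beta=2$. Define vectors in $\mathbb R^d$ by
$$S_j=\big(\operatorname{tr}A_j^s(K'-K)\big)_{s\le d},\qquad Z_j=(g_je_1+S_j)/\delta.$$
Lemma 4 shows that w.h.p.
$$\big|g_j'/\delta-|Z_j|\big|\le32L^3\Delta^4\quad(j\in\mathcal C),\qquad\qquad g'_j\ge L^2\sigma\quad(j\notin\mathcal B\cup\mathcal C).\tag{10}$$

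**Proposition 6 (local limit theorem).** Fix $k\ge1$ and a bounded subset $\mathcal F$ of the Schwartz space on $\mathbb R^d$. W.h.p., uniformly over distinct $j_1,\dots,j_k\in\mathcal C$ and $F_1,\dots,F_k\in\mathcal F$,
$$\mathbb E_X\prod_{i\le k}F_i(Z_{j_i})=\prod_{i\le k}\Big(\delta^dp_\sigma(g_{j_i})\int F_i\Big)+O\big(N^{o(1)}\Delta^{dk+1}\big).$$

*Proof.* Fix $X$ satisfying (8) and, if $\beta=1$, the conclusion of Proposition 5 with $r=2k$. The vector $S=(S_{j_i})_{i\le k}$ is $N^{-1/2}$ times a sum of $m$ independent copies of
$$Y=N(x'-x_\alpha)\big(A^s_{j_i}[\alpha]\big)_{i,s}\in\mathbb R^{dk}.$$

*Moments of one step.* We claim that
$$|\mathbb E_XY|\prec N^{-1/2},\qquad \|\mathbb E_XYY^T-c_NI\|\prec N^{-1/2},\qquad\mathbb E_X|Y|^3\prec1.\tag{11}$$
Let $A,A'$ be among the $A_{j_i}^s$. The mean of the coordinate belonging to $A$ is $-N\Omega^{-1}\operatorname{tr}(AT_0)$. So the first and third bounds follow from (8).

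Since $\pi_\alpha$ is proportional to $1/s_\alpha$, the second moments are
$$\frac{N^2}\Omega\sum_\alpha\Big(2+\Big(\frac{x_\alpha^2}{s_\alpha}-1\Big)\Big)A[\alpha]A'[\alpha].$$
By orthonormality of the eigenvectors,
$$\sum_\alpha A[\alpha]A'[\alpha]=2\operatorname{tr}AA'-2\sum_aA_{aa}A'_{aa}=4\cdot\mathbf 1_{A=A'}+O(L^4/N).$$
The remaining sum is a combination of boundedly many terms $\langle v,T_iv'\rangle$ with $i\in\{1,2\}$. Here $v$ and $v'$ are entrywise products of two eigenvectors or their conjugates, so their norms are at most $LN^{-1/2}$. Each term is at most $L^3N^{-1/2}$, which proves (11).

*The characteristic function.* Let $\varphi(\theta)=\mathbb E_Xe^{i\theta\cdot Y}$. The characteristic function of $S/\sigma$ is
$$\Psi(t)=\varphi(\theta)^m,\qquad\theta=t/(\sigma\sqrt N).$$
Fix $\varepsilon>0$, small in terms of $k$ and $\kappa$, and consider $|t|\le N^\varepsilon/\Delta$. Then $|\theta|\le N^{\varepsilon+\kappa-1/2}\le N^\varepsilon$. As in [AP], we split the frequencies into ranges.

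1. *$|t|\le N^\varepsilon$.* By (11), $\varphi(\theta)=1-c_N|\theta|^2/2+O\big(N^{o(1)}(N^{-1/2}|\theta|+|\theta|^3)\big)$. Hence $|\Psi(t)-e^{-|t|^2/2}|\prec N^{3\varepsilon}\Delta$.

2. *$|t|>N^\varepsilon$ and $|\theta|\le N^{-\varepsilon}$.* Taylor expansion of the symmetrized step and (11) give $|\varphi(\theta)|^2\le1-c|\theta|^2$. Hence $|\Psi(t)|\le e^{-c|t|^2}$.

3. *$N^{-\varepsilon}<|\theta|\le N^\varepsilon$.* This range occurs only if $\beta=1$, since $\kappa\le1/3$ otherwise. Let $B=\sum_{i,s}\theta_i^sA^s_{j_i}$, and choose $i$ with $|\theta_i|\ge|\theta|/\sqrt k$. Then $B^2u_{j_i}=|\theta_i|^2u_{j_i}$. By (8), Proposition 5 applies to $B$ with $y=Bu_{j_i}/|\theta_i|^2$. Averaging first over $x'$, we get
$$|\varphi(\theta)|\le\sum_\alpha\pi_\alpha|\phi_\alpha(NB[\alpha])|\le1-N^{-1/25}.$$
Hence $|\Psi(t)|\le\exp(-cN^{1/100})$.

Together these give
$$\int_{|t|\le N^\varepsilon/\Delta}|\Psi(t)-e^{-|t|^2/2}|\,dt\le N^{C_k\varepsilon}\Delta.$$

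*Inversion.* Apply Fourier inversion to $F_1\otimes\dots\otimes F_k$, with frequency variable $\omega=\Delta t$. The region $|\omega|>N^\varepsilon$ contributes less than any power of $N$. So replacing $S$ by a Gaussian vector of covariance $\sigma^2I$ changes the expectation by $O(N^{C_k\varepsilon}\Delta^{dk+1})$.

For the Gaussian vector, the expectation is the product of the factors
$$\delta^d\int F_i(y)\,p_\sigma(\delta y-g_{j_i}e_1)\,dy=\delta^dp_\sigma(g_{j_i})\int F_i+O(\Delta^{d+1}).$$
Each factor is $O(\Delta^d)$. Since $\varepsilon$ is arbitrarily small, the claim follows. ∎

### Intermediate scales

Put $D=|\mathcal C|/(N\sigma^d)$, so that $|\mathcal C|\Delta^d=N\delta^dD$.

**Proposition 7.**

(a) For every $\kappa\le1/d$ and $\varepsilon>0$, w.h.p. $D\le N^\varepsilon$.

(b) If $\kappa<1/d$, then $\Theta_w(H';\delta)-\Theta_w(H;\sigma)\to0$ in probability.

*Proof.* Let $q_j=w(\gamma_j)\delta^dp_\sigma(g_j)$. By (9) and (10), w.h.p.
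$$\Theta_w(H;\sigma)=\frac1{N\delta^d}\sum_{j\in\mathcal C}q_j+O(\Delta),\tag{12}$$
$$\Theta_w(H';\delta)=\frac1{N\delta^d}\sum_{j\in\mathcal C}w(\gamma_j)p_1(Z_j)+O(\Delta+L^3\Delta D).$$
In the second line we used $d\le3$. Proposition 6 with $k=1,2$ gives, w.h.p.,
$$\mathbb E_X\Big(\frac1{N\delta^d}\sum_{j\in\mathcal C}\big(w(\gamma_j)p_1(Z_j)-q_j\big)\Big)^2\le N^{o(1)}\Big(\frac D{N\delta^d}+D^2\Delta\Big).$$
If $\kappa<1/d$, Chebyshev's inequality yields $c=c(\kappa)>0$ such that w.h.p.
$$|\Theta_w(H';\delta)-\Theta_w(H;\sigma)|\le N^{-c}(1+D).\tag{13}$$
So (b) follows from (a).

To prove (a), let $h(\kappa)$ be the infimum of all $\eta\ge0$ such that w.h.p.
$$\#\{j:g_j\le N^{-\kappa}\}\le N^{1-d\kappa+\eta}.$$
Let $h^*(\kappa)=\sup_{0<\kappa'\le\kappa}h(\kappa')$. Trivially $h^*(\kappa)\le d\kappa$. Since $3L^2\sigma=N^{-0.95\kappa+o(1)}$, for every $\varepsilon>0$ we have w.h.p.
$$D\le N^{h^*(0.95\kappa)+\varepsilon}.\tag{14}$$

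Now let $\kappa<1/d$ and take $w=1$ on $[-2,2]$. By (12) and (13), w.h.p.
$$\#\{j:g'_j\le\delta\}\le CN\delta^d\,\Theta_w(H';\delta)\le CN\delta^d(1+D).$$
The laws of $H'$ and $H$ are asymptotically equal, so (14) gives $h(\kappa)\le h^*(0.95\kappa)$. Hence $h^*(\kappa)\le h^*(0.95^n\kappa)\le d\,0.95^n\kappa$ for every $n$. Thus $h^*=0$ on $(0,1/d)$, and (14) proves (a). ∎

### The scale of the smallest gaps

Let $f(u,x)=f_0(u^2,x)$ with $0\le f_0\in C_c^\infty(\mathbb R^2)$, and put
$$w(x)=\int_{\mathbb R^d}\big(1-e^{-f(|y|,x)}\big)\,dy.\tag{15}$$

**Proposition 8.**
$$\mathbb E\exp\Big(-\sum_{j<N}f(N^{1/d}g_j,\gamma_j)\Big)=\mathbb E\exp\big(-\Theta_w(H;N^{-0.95/d})\big)+o(1).$$

*Proof.* Take $\kappa=1/d$, so that $N\delta^d=1$. We may evaluate the left side at $H'$. Put $F_j(y)=1-e^{-f(|y|,\gamma_j)}$. By (9), $\mathcal B$ is empty w.h.p. By (10) and Proposition 7(a), the left side equals
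$$\mathbb E\prod_{j\in\mathcal C}\big(1-F_j(Z_j)\big)+o(1).$$
With $q_j$ as before, $\max q_j=O(\Delta^d)$. By (12), $\sum_{\mathcal C}q_j-\Theta_w(H;\sigma)\to0$ in probability. It therefore suffices to show that
$$\mathbb E_X\prod_{j\in\mathcal C}\big(1-F_j(Z_j)\big)-\prod_{j\in\mathcal C}(1-q_j)\to0\quad\text{in probability.}\tag{16}$$

Fix $A>0$. Let $\mathcal C'\subset\mathcal C$ be determined by $X$ and satisfy $\sum_{\mathcal C'}q_j\le A+1$. Write $\mathsf e_k$ for the $k$-th elementary symmetric polynomial in variables indexed by $\mathcal C'$. For fixed $k$, Propositions 6 and 7(a) give, w.h.p.,
$$\mathbb E_X\,\mathsf e_k\big((F_j(Z_j))_j\big)-\mathsf e_k\big((q_j)_j\big)=O(N^{o(1)}D^k\Delta)=o(1).$$
For $a_j\in[0,1]$, Bonferroni's inequalities state that
$$\Big|\prod_j(1-a_j)-\sum_{i<k}(-1)^i\mathsf e_i(a)\Big|\le\mathsf e_k(a).$$
Also $\mathsf e_k(q)\le(A+1)^k/k!$. Letting $N\to\infty$ and then $k\to\infty$ proves (16) with $\mathcal C'$ in place of $\mathcal C$.

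If $\sum_{\mathcal C}q_j\le A$, choose $\mathcal C'=\mathcal C$. Otherwise choose $\mathcal C'$ with $A\le\sum_{\mathcal C'}q_j\le A+1$. In that case both terms in (16) are at most $e^{-A}+o(1)$ w.h.p. Letting $A\to\infty$ proves (16). ∎

## 5. An almost microscopic scale

Fix $w$ and $0<\kappa_0\le1/200$. In this section $\sigma=N^{-\kappa_0}$ and $\Theta(H)=\Theta_w(H;\sigma)$.

Let $G$ have density proportional to $e^{-\beta\operatorname{tr}G^2/4}$, so that $N^{-1/2}G$ is the GOE or GUE. Let $\vartheta_N$ be a median of $\Theta(N^{-1/2}G)$. Put $\vartheta=\vartheta_N$ if $\mu=0$, and $\vartheta=\vartheta_{N-1}$ if $\mu>0$.

**Proposition 9.** $\Theta(H)-\vartheta\to0$ in probability.

We add and then remove a small Gaussian component, as in [ESY]. Concentration and a change of measure replace the analysis of Dyson Brownian motion.

*Proof.* **Step 1: Gaussian matrices.** We claim that for fixed $\eta>0$ and large $N$,
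$$\mathbb P\big(|\Theta(N^{-1/2}G+Mee^*)-\vartheta|>\eta\big)\le e^{-N^{0.9}}.\tag{17}$$
We use the Prékopa–Leindler inequality as in Maurey [M]; see [J] for a related application to gaps.

First let $\mu=0$. The ordered eigenvalues have density
$$\varrho(\lambda)\propto e^{-\beta N|\lambda|^2/4}\prod_{k<l}(\lambda_l-\lambda_k)^\beta$$
on a convex cone, and every factor is log-concave. For two configurations $\lambda,\tilde\lambda$, put $\ell_j=\min(1,|\log(g_j/\tilde g_j)|)$. Then
$$\frac{\varrho((\lambda+\tilde\lambda)/2)}{\sqrt{\varrho(\lambda)\varrho(\tilde\lambda)}}\ge\prod_j\Big(\frac{g_j+\tilde g_j}{2\sqrt{g_j\tilde g_j}}\Big)^\beta\ge\exp\Big(c\sum_j\ell_j^2\Big).$$
Moreover $|p_\sigma(g_j)-p_\sigma(\tilde g_j)|\le C\sigma^{-d}\ell_j$. So if the two values of $\Theta$ differ by at least $\eta$, then
$$\sum_j\ell_j^2\ge cN\sigma^{2d}\eta^2\ge c\eta^2N^{0.97}.$$
Prékopa–Leindler now gives $\mathbb P(\Theta\le x)\,\mathbb P(\Theta\ge x+\eta)\le e^{-c\eta^2N^{0.97}}$ for all $x$. Taking $x=\vartheta$ and $x=\vartheta-\eta$ proves (17).

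Now let $\mu>0$. The compression of $G$ to $e^\perp$ is a Gaussian matrix of size $N-1$, and $\|G\|\le3\sqrt N$ except with probability $e^{-cN}$. By (3) and the bound $|p_\sigma'|\le C\sigma^{-4}$, our statistic is within $O(N^{-1/2}\sigma^{-4})$ of the statistic of the ensemble of size $N-1$. This error also covers dropping the last gap and changing $N$ to $N-1$ in $\sigma$, $\gamma_j$ and the normalization. So (17) follows from the concentration bound just proved.

**Step 2: matrices with a Gaussian component.** Let $t=N^{-3/4}$. Let $X^0$ have the same diagonal as $X$ and the off-diagonal coordinates $(1-t/(\beta s_\alpha))^{1/2}x_\alpha$. Then $X^0/\sqrt{1-t}$ is admissible.

Let $X,G,\tilde G$ be independent, with $\tilde G$ distributed as $G$. Consider the matrices
$$N^{-1/2}X^0+Mee^*\qquad\text{and}\qquad\sqrt{(1-t)/N}\,\tilde G+Mee^*.$$
By (1) and (3), both spectra lie w.h.p. in one deterministic Euclidean ball $\mathcal R\subset\mathbb R^N$ of radius $N^{-0.45}$. Its centre is $(\sqrt{1-t}\,\gamma_k)_k$, with last coordinate $M$ if $\mu>0$.

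Put
$$P(\lambda)=\mathbb P\big(|\Theta(\operatorname{diag}\lambda+\sqrt{t/N}\,G)-\vartheta|>\eta\big).$$
By invariance of $G$, the matrix $\operatorname{diag}\lambda$ may be replaced by any matrix of the same symmetry class with spectrum $\lambda$. By (17), some $\tilde\lambda\in\mathcal R$ therefore has $P(\tilde\lambda)\le2e^{-N^{0.9}}$.

Changing $\tilde\lambda$ to $\lambda$ shifts the diagonal of $G$ by $\sqrt{N/t}\,(\lambda-\tilde\lambda)$. Apply Cauchy–Schwarz with the Gaussian likelihood ratio. For all $\lambda\in\mathcal R$,
$$P(\lambda)^2\le P(\tilde\lambda)\,e^{N|\lambda-\tilde\lambda|^2/t}\le2\exp(4N^{0.85}-N^{0.9})\to0.$$
So the proposition holds with $X^0+\sqrt t\,G$ in place of $X$.

Let $X^t$ be this matrix with the diagonal of $\sqrt t\,G$ removed. It is admissible, with exactly the same variances as $X$. Let $K^t=\sqrt N(X^t+\mu J)$. By Lemma 2, the independent matrix $\sqrt{Nt}\operatorname{diag}(G_{aa})$ has entries $\prec\sqrt t$ in the eigenbasis of $K^t$. By Lemma 4(a), the removal changes $\Theta$ by $\prec\sigma^{-4}\sqrt t$. So the proposition holds for $X^t$.

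**Step 3: removing the Gaussian component.** We use Lindeberg replacement, as in [TV]. Let $q(x)=e^{-x^2/\sigma^2}$ and $c_\sigma=p_\sigma(0)/\int q^2=O(\sigma^{-4})$. Define
$$\tilde\Theta=\frac{c_\sigma}{2N}\int w(E/N)\Big[\big(\operatorname{tr}q(K-E)\big)^2-\operatorname{tr}q^2(K-E)\Big]dE.$$
Expanding the square gives
$$\tilde\Theta=\frac1N\sum_{k<l}p_\sigma(\Lambda_l-\Lambda_k)\Big[w\Big(\frac{\lambda_k+\lambda_l}2\Big)+O(N^{-1})\Big].$$
By rigidity, the terms with $l=k+1$ sum to $\Theta+o(1)$ w.h.p. Terms with $l\ge k+2$ are negligible unless $g_k+g_{k+1}\le\sigma\log N$. By Lemmas 2 and 3, their expected total is $\prec\sigma^{3\beta-d}\le\sigma$. Hence $\tilde\Theta-\Theta\to0$ in probability, for both $X$ and $X^t$.

It remains to show that $\mathbb Eh(\tilde\Theta-\vartheta)$ differs by $o(1)$ between $X$ and $X^t$, for each $h\in C_c^\infty(\mathbb R)$. Replace the off-diagonal coordinates one at a time. All intermediate matrices are admissible.

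Let $K$ correspond to one of them. Put $B=\sqrt NE_\alpha$ and $R=(z-K)^{-1}$, where $|\Im z|=\sigma$. In the eigenbasis of $K$, for $r\ge1$,
$$|\operatorname{tr}R(BR)^r|\le\sigma^{-1}\Big(\max_{k,l}|B_{kl}|\sum_k|z-\Lambda_k|^{-1}\Big)^r.$$
By Lemma 2, the bracket is $\prec(\sqrt N\sigma)^{-1}$ and $|\operatorname{tr}R|\prec\sigma^{-1}$, uniformly in $z$. Summing the Taylor series in $y$, we get for each fixed $r\ge0$
$$\sup_{|y|\le2N^{1/5}}\big|\partial_y^r\operatorname{tr}(z-K-yB)^{-1}\big|\prec\sigma^{-1}(\sqrt N\sigma)^{-r}.$$
Cauchy's formula on the lines $\Im z=\pm\sigma$ then gives $\partial_y^r\operatorname{tr}q(K+yB-E)\prec(\sqrt N\sigma)^{-r}$. The same holds for $q^2$. Hence $\partial_y^r\tilde\Theta\prec\sigma^{-4}(\sqrt N\sigma)^{-r}$.

Let $\Phi(y)$ be the value of $h(\tilde\Theta-\vartheta)$ when coordinate $\alpha$ is set to $y$. We have shown that
$$\sup_{|y|\le N^{1/5}}|\Phi^{(r)}(y)|\prec N^{-r/2}\sigma^{-5r}\qquad(1\le r\le5).$$
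These derivatives are also bounded by $N^C$ deterministically, for all $y$.

The function $\Phi$ is independent of $x_\alpha$ and $x^t_\alpha$. These two variables have equal first and second moments, and their third and fourth moments differ by $O(t)$. By Taylor's formula with fifth-order remainder, the $O(N^2)$ replacements change the expectation by
$$\prec N^2\sigma^{-25}\big(tN^{-3/2}+N^{-5/2}\big)=O(N^{-1/8}).\qquad∎$$

## 6. Proof of the Theorem

Take $f$ and $w$ as in (15). Choose $n$ such that $\kappa_0=0.95^n/d\le1/200$. By Proposition 9, $\Theta_w(H;N^{-\kappa_0})-\vartheta\to0$ in probability.

Apply Proposition 7(b) $n-1$ times, using each time that $H'$ and $H$ have asymptotically the same law. This gives $\Theta_w(H;N^{-0.95/d})-\vartheta\to0$ in probability. By Proposition 8,
$$\mathbb E\exp\Big(-\sum_{j<N}f\big(N^{1+1/d}(\lambda_{j+1}-\lambda_j),\gamma_j\big)\Big)=e^{-\vartheta}+o(1).\tag{18}$$

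Since $\max_{j<N}|\lambda_j-\gamma_j|\to0$ in probability, convergence of the process with marks $\gamma_j$ is equivalent to convergence of $\chi_N$.

Apply (18) first to the GOE or GUE. By Lemma 1, $e^{-\vartheta_N}$ converges to the Laplace functional at $f$ of the stated Poisson process. The same is then true of $e^{-\vartheta_{N-1}}$. So the left side of (18) has this limit for every admissible $X$ and every $\mu$.

The functions $f$ uniformly approximate every nonnegative element of $C_c([0,\infty)\times\mathbb R)$, with supports in a common compact set. They therefore determine convergence in law, and the Theorem follows. ∎

For the Corollary, use
$$\int_{-2}^2(4-x^2)^{3/2}dx=6\pi,\qquad\int_{-2}^2(4-x^2)^2dx=\frac{512}{15}.$$
A symmetric sign matrix is $\sqrt N H$ with $\mu=0$. The adjacency matrix of $G(N,p)$ is $\sqrt{Np(1-p)}\,H-pI$, where $\mu=\sqrt{p/(1-p)}$ and $X$ is admissible with zero diagonal.
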